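\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BIS}{\#\textnormal{\textbf{BIS}}}
\newcommand{\Hdel}{H^{\mathrm{del}}}
\newcommand{\Hcon}{H^{\mathrm{con}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\allowdisplaybreaks

\title{A sharp threshold for positively weighted Boltzmann machines with $q$-state units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how strongly one state must be favoured for the ferromagnetic $q$-state Potts model to be tractable on all graphs at all temperatures. If the external field is at least $\log(q-1)-2(q-2)/q$, the random-cluster Glauber dynamics mixes in polynomial time and gives an FPRAS. At smaller positive fields the problem is \BIS-hard. The algorithm rests on a new correlation inequality, proved by deletion and contraction.
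\end{abstract}

\maketitle

\section{Introduction}

Boltzmann machines \cite{AHS85,Smo86} are usually introduced with binary units, but categorical data such as ratings calls for units with $q$ states \cite{SMH07}. Training such a model requires samples from it. When the weights are nonnegative and reward agreement, the machine is the ferromagnetic Potts model, and its biases form the external field.

For binary units, a consistent bias keeps the model tractable however large the weights are. Jerrum and Sinclair \cite{JS93} gave a fully polynomial randomised approximation scheme (FPRAS) for the ferromagnetic Ising model whenever all fields point the same way. Recently Feng, Guo and Yang \cite{FGY26a} proved polylogarithmic mixing of the alternating-scan sampler for restricted machines with nonnegative biases and positive weights bounded away from zero.

For $q\ge3$ the model has first-order phase transitions, and at zero field it is \BIS-hard to approximate \cite{GJ12,GSVY16}. Here \BIS{} is the problem of counting independent sets in bipartite graphs, for which no FPRAS is known \cite{DGGJ04}. The polynomial-time algorithms we know of restrict the temperature or the graph; see \cite{BGPZ26} and its references. The general algorithm of Liu and Yin \cite{LY26} takes time $\exp(\widetilde O(m^{1/3}))$ on graphs with $m$ edges. In this paper we show that a small fixed bias restores polynomial time without any such restriction, and we find the exact bias needed.

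A \emph{positively weighted machine with $q$-state units} consists of a graph $G=(V,E)$, weights $J_e>0$, and biases $h_v$ towards state $1$. A configuration $\sigma:V\to\{1,\dots,q\}$ has energy
\[
 \mathcal H(\sigma)=\sum_{e=\{u,v\}\in E}J_e\,\one[\sigma_u=\sigma_v]+\sum_{v\in V}h_v\,\one[\sigma_v=1].
\]
The Gibbs distribution is $\mu(\sigma)=e^{\mathcal H(\sigma)}/Z$, where $Z$ is the partition function. The machine is \emph{restricted} if $G$ is bipartite. An instance is given by the numbers $w_e=e^{J_e}-1$ and $e^{h_v}$, which are rationals written in binary. Define
\[
 h_c(q)=\log(q-1)-\frac{2(q-2)}{q}.
\]

\begin{theorem}\label{thm:main}
Fix an integer $q\ge3$.
\begin{enumerate}
\item[(i)] For positively weighted machines with $h_v\ge h_c(q)$ for all $v$, there is an FPRAS for $Z$. One can also sample from $\mu$ within total variation distance $\varepsilon$ in time polynomial in the input length and $\log(1/\varepsilon)$.
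\item[(ii)] Fix $0<h<h_c(q)$ with $e^h$ rational. For positively weighted restricted machines with $h_v=h$ for all $v$, an FPRAS for $Z$ would give an FPRAS for \BIS.
\end{enumerate}
\end{theorem}

Part (i) places no bound on the degrees and no upper or lower bound on the weights. It also includes the threshold itself. Since $h_c(2)=0$, it extends the Jerrum--Sinclair theorem to every $q$, and by part (ii) the extension is the best possible unless \BIS{} has an FPRAS.

The threshold is small: $h_c(3)\approx0.0265$ and $h_c(4)\approx0.0986$. Thus favouring one of three states by $2.7\%$ is enough. The number $h_c(q)$ is known in statistical physics as the field at which the first-order transition line of the mean-field Potts model ends \cite{BCC06,GRW10}. The theorem shows that this mean-field endpoint governs all graphs.

\subsection{Random-cluster systems}

The local spin dynamics cannot prove Theorem~\ref{thm:main}(i) from an arbitrary start. On a large complete bipartite graph with constant weights, the configurations dominated by state $2$ trap them at any fixed field. We use the random-cluster representation instead, which also makes sense for real $q$.

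Throughout the paper $r=q-1$. For $A\subseteq E$, a \emph{cluster} is a component of $(V,A)$. Edges in $A$ are \emph{open} and the others are \emph{closed}. Writing $h(C)=\sum_{v\in C}h_v$, define
\begin{equation}\label{eq:rc}
 \phi(A)=\frac1Z\prod_{e\in A}w_e\prod_{\text{clusters }C}\bigl(e^{h(C)}+r\bigr).
\end{equation}
For integer $q$ the normalising constant is the partition function $Z$ above. A sample from $\phi$ gives one from $\mu$ by assigning states to the clusters independently: $C$ gets state $1$ with weight $e^{h(C)}$, and each other state with weight $1$ \cite{ES88,BBCK00}.

\begin{definition}
Let $q>2$ and $w,h\ge0$ be real. A \emph{$(q,w,h)$-system} is a distribution \eqref{eq:rc} on a simple graph in which all edge activities are positive, $w_e\ge w$ for all $e$, and $h_v\ge h$ for all $v$.
\end{definition}

A lower bound on the edge activities lowers the threshold. For $w>0$ put
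\begin{equation}\label{eq:hc}
 h_c(q,w)=\log r-\frac{\sqrt{\beta\gamma}}{\sqrt{\beta\gamma}-1}\log\frac\gamma\beta,
 \qquad\text{where }\beta=1+\frac wr,\quad\gamma=1+w,
\end{equation}
and put $h_c(q,0)=h_c(q)$. This function is positive, continuous and decreasing in $w$ (Lemma~\ref{lem:onestep}). The \emph{Glauber dynamics} for $\phi$ picks a uniformly random edge and resamples its state given all the other edges.

\begin{theorem}\label{thm:gap}
Fix real numbers $q>2$ and $w\ge0$. There is a constant $C=C(q,w)$ with the following property. For every $s\ge0$ and every $(q,w,h_c(q,w)+s)$-system with $n$ vertices and $m\ge1$ edges, the Glauber dynamics has relaxation time
\[
 \trel\le C\,m\,\bigl(1+\min\{n,1/s\}\bigr)^{C}.
\]
\end{theorem}

For fixed $s>0$ this is $O(m)$, which is optimal. At the threshold it is polynomial. The corresponding results for the Ising model are due to Guo and Jerrum \cite{GJ18}, Feng, Guo and Wang \cite{FGW23}, and Chen and Zhang \cite{CZ23}. They go through the even-subgraph representation of that model, which we do not use.

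Formula \eqref{eq:hc} comes from two-spin systems. On a tree, merging the states $2,\dots,q$ turns the Potts model into the two-spin system with parameters $(\beta,\gamma,\lambda)$, where $\lambda=re^{-h}$; this is the rank-two approximation of \cite{BBC23}. The condition $h\ge h_c(q,w)$ then reads $\lambda\le\lambda_c(\beta,\gamma)$, the threshold of Guo and Lu \cite{GL18}.

This does not reduce the problem to known results, for two reasons. First, $\beta,\gamma>1$. In that regime worst-case correlation decay fails, and \cite{FGY26a} singles it out as open. The algorithms of \cite{GLL20,FGY26b} for it stop at a threshold below $\lambda_c$. Second, on a graph with cycles the merged model is no longer a two-spin system. Cycles make the unfavoured states more likely, so they work against the field.

Our main tool is a correlation inequality that handles both difficulties. Given $A\sim\phi$, \emph{mark} each cluster $C$ independently with probability $e^{h(C)}/(e^{h(C)}+r)$, and let $x_v\in\{0,1\}$ indicate that the cluster of $v$ is marked. For integer $q$, this is the event $\sigma_v=1$. Define the \emph{effective field} at $v$ by
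\[
 H_v=\log\frac{r\Pr[x_v=1]}{\Pr[x_v=0]}.
\]
Its derivative in $h_z$ is the influence of $v$ on $z$:
\begin{equation}\label{eq:inf}
 \frac{\partial H_v}{\partial h_z}=\Pr[x_z=1\mid x_v=1]-\Pr[x_z=1\mid x_v=0]=\frac{\Cov(x_v,x_z)}{\Var(x_v)}.
\end{equation}

\begin{theorem}\label{thm:influence}
Let $q>2$ and $h_*\ge0$. Consider \eqref{eq:rc} on any finite multigraph with $h_c(q,w_e)\le h_*$ for every edge $e$ and $h_z\ge h_*$ for every vertex $z$. Then for every vertex $v$,
\begin{equation}\label{eq:star}
 \sum_{z\in V}(h_z-h_*)\frac{\partial H_v}{\partial h_z}\le H_v-h_*.
\end{equation}
\end{theorem}

This inequality plays the role that the GHS inequality \cite{GHS70} plays for the Ising model. Suppose all biases are at least $h_c(q)+s$ with $s>0$. Since $\Var(x_v)\le re^{-H_v}$, it gives
\[
 \Var\Bigl(\sum_v x_v\Bigr)\le\frac{r\,n}{\mathrm e\,s}
\]
on every graph at every temperature. In particular, on any lattice the magnetisation cannot jump at a field above $h_c(q)$.

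Some questions remain. The hardness proof uses small weights, so we do not know whether $h_c(q,w)$ is the exact threshold for a fixed $w>0$. We do not treat negative fields, and we have not optimised the exponent in Theorem~\ref{thm:gap}. Part (ii) of Theorem~\ref{thm:main} is conditional, because the complexity of \BIS{} itself is unresolved.

\section{Proof overview}

\subsection{All-to-one influence bound}
On a tree, \eqref{eq:star} follows from a one-variable inequality for the tree recursion. That inequality is the one behind the potential function of Guo and Lu \cite{GL18}. For two-spin systems one passes from trees to general graphs by the self-avoiding walk tree \cite{Wei06}. This pins vertices to the unfavoured state, which destroys the lower bound on the fields.

We use deletion and contraction, both of which preserve that lower bound. Take an edge $e=\{u,v\}$. Its interaction splits into two parts in many ways, indexed by a number $a\ge0$. In one part $e$ is removed and both endpoints receive an extra field $a$. In the other, $u$ and $v$ have the same mark. For $a=0$ this is the usual random-cluster expansion.

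We choose $a$ so that \emph{the two parts give the same marginal at $v$}. Then learning which part occurred says nothing about $x_v$, and the influence of $v$ is the average of its influences in the two parts. The second part is not a Potts model when $a>0$, but an FKG inequality bounds its influences by those of the contracted graph. Induction on the number of edges leaves one explicit inequality in $a$, and it holds exactly when $h_*\ge h_c(q,w_e)$.

\subsection{From influences to mixing}
We analyse the Glauber dynamics by a localisation scheme \cite{CE22} of field-dynamics type \cite{CFYZ21,CZ23}. Closed edges are revealed gradually, and this raises the activities of the remaining edges. We run the scheme so that at time $t$ all activities are at least $t$.

While $t$ is bounded, Theorem~\ref{thm:influence} controls the covariance of the edge variables. Large degrees do no harm, because a vertex of large weighted degree is marked with overwhelming probability. For large $t$, a direct exploration shows that the edges are almost independent.

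At the threshold we use that $h_c(q,t)$ decreases linearly in $t$. The localisation therefore moves the system away from criticality, and the total loss is of the form $\exp(O(\int \mathrm dt/(t+1/n)))=n^{O(1)}$. Integrating a diverging susceptibility in this way follows \cite{BD24,CCYZ25}.

\subsection{Hardness}
For $0<h<h_c(q)$, a complete bipartite graph at a suitable temperature has exactly two phases. We use it as a binary unit whose bias is set by a tiny change of temperature. Weak edges between such units simulate a binary ferromagnet with arbitrary biases, which encodes \BIS. The use of a first-order transition as a gadget, and the encoding of \BIS{} by mixed fields, are due to Goldberg and Jerrum \cite{GJ12,GJ07}.

\section{Preliminaries}

We write $\omega_e=\one[e\in A]$ and $p_e=w_e/(1+w_e)$. All fields are nonnegative. A loop multiplies the total weight of every configuration of the other edges by the same constant, so loops are discarded whenever they arise.

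\subsection{Markov chain and mixing time}
The Dirichlet form of the Glauber dynamics is
\begin{equation}\label{eq:dirichlet}
 \mathcal E(f)=\frac1m\sum_A\sum_{e\notin A}\phi(A)\,\frac{\phi(A\cup e)}{\phi(A)+\phi(A\cup e)}\bigl(f(A\cup e)-f(A)\bigr)^2 .
\end{equation}
The relaxation time $\trel$ is the least constant with $\Var_\phi(f)\le\trel\,\mathcal E(f)$ for all $f$. The transition matrix is positive semidefinite. Hence from any start the chain is within total variation distance $\varepsilon$ of $\phi$ after
\begin{equation}\label{eq:mix}
 \Bigl\lceil\trel\log\frac1{\varepsilon\min_A\phi(A)}\Bigr\rceil
\end{equation}
steps \cite[Theorem 12.4]{LP17}.

\subsection{Monotonicity}
The standard random-cluster measure with cluster weight $\rho$ gives $A$ the weight $\rho^{k(A)}\prod_{e\in A}w_e$, where $k(A)$ is the number of clusters.

\begin{proposition}[{\cite[Chapter 3]{Gri06}}]\label{prop:rc}
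Consider this measure on a finite multigraph with $\rho\ge1$.
\begin{enumerate}
\item[(a)] Given all other edges, $e$ is open with probability $p_e$ if its endpoints are joined by the other open edges, and with probability $w_e/(w_e+\rho)$ otherwise. Conditioning on $e$ being closed, or open, gives the measure on the graph with $e$ deleted, or contracted.
\item[(b)] Increasing functions are positively correlated, and their expectations are nondecreasing in each $w_e$.
\end{enumerate}
\end{proposition}

Add to $G$ a \emph{ghost} vertex $g$, joined to each $v$ by an edge of activity $e^{h_v}-1$. Let $\widehat\phi$ be the standard measure with cluster weight $q$ on this graph. Summing over the ghost edges at a cluster $C$ gives the factor $q+(e^{h(C)}-1)=e^{h(C)}+r$. So $\phi$ is the marginal of $\widehat\phi$ on $E$. In particular $\phi$ is stochastically increasing in every $w_e$ and every $h_z$.

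Let $C_v$ be the cluster of $v$. Define
\[
 m_v(A)=\frac{e^{h(C_v)}}{e^{h(C_v)}+r},\qquad
 \pi_e(A)=\begin{cases}1&\text{if }C_u=C_v,\\ m_um_v+(1-m_u)(1-m_v)/r&\text{otherwise,}\end{cases}
\]
for $e=\{u,v\}$. The function $m_v$ is increasing in $A$ and in the fields, and $\Pr[x_v=1]=\E m_v$. Therefore
\begin{equation}\label{eq:mono}
 H_v\text{ is nondecreasing in every }w_e\text{ and every }h_z .
\end{equation}
Since $m_v\ge1/q$, we have $\pi_e\in[1/q,1]$. From \eqref{eq:rc}, $\phi(A\cup e)=w_e\pi_e(A)\phi(A)$ whenever $e\notin A$. Conditioning on the edges other than $e$ then gives
\begin{equation}\label{eq:edge}
 \E\,\omega_e=p_e\,\E\,\pi_e .
\end{equation}

\subsection{The marks}
The joint law of $(A,x)$ is supported on pairs in which $x$ is constant on clusters. Such a pair has weight
\begin{equation}\label{eq:joint}
 \prod_{e\in A}w_e\cdot e^{\sum_vh_vx_v}\cdot r^{\#\{\text{unmarked clusters}\}} .
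\end{equation}
The next lemma is a form of positive association for the fuzzy Potts model \cite{Hag99,KW07}. A proof is in Appendix~\ref{app:marks}.

\begin{lemma}\label{lem:marks}
Let $q\ge2$. For all vertices $u,v,z$ we have $\Cov(x_v,x_z)\ge0$, and the probability $\Pr[C_u=C_v\mid x_u=x_v=0]$ is nonincreasing in $h_z$.
\end{lemma}

\section{All-to-one influence bound}

We prove Theorem~\ref{thm:influence}. For $w>0$, $\theta\in[1/r,1]$ and $0\le a<\log(1+w)$, define
\[
 \Theta(a,\theta,w)=a\left(\frac{e^a}{1+w-e^a}+\frac{e^{-a}}{1+w\theta-e^{-a}}\right)+\log\frac{\theta\,(1+w-e^a)}{1+w\theta-e^{-a}} .
\]
The following calculus lemma is proved in Appendix~\ref{app:onestep}.

\begin{lemma}\label{lem:onestep}
Let $q>2$. In the range above, $\Theta(a,\theta,w)\ge-h_c(q,w)$. The function $h_c(q,\cdot)$ is positive and continuous on $[0,\infty)$. For every $T>0$ there is $c=c(q,T)>0$ such that
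\[
 h_c(q,w)-h_c(q,w')\ge c\,(w'-w)\qquad\text{for }0\le w\le w'\le T .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:influence}]
Write $D=\sum_z(h_z-h_*)\,\partial/\partial h_z$ and $H=H_v$. We show $DH\le H-h_*$ by induction on the number of edges. If $v$ is isolated then $H=h_v$ and equality holds. Otherwise take an edge $e=\{u,v\}$ and write $w=w_e$.

\smallskip\noindent\emph{Step 1: the effect of $e$.}
Let $P_{ij}$ be the total weight \eqref{eq:joint}, in $G-e$, of the pairs with $x_u=i$ and $x_v=j$. Put
\[
 \theta=\frac1r+\Bigl(1-\frac1r\Bigr)\Pr\nolimits_{G-e}[C_u=C_v\mid x_u=x_v=0],\qquad\gamma=1+w,\qquad\beta_\theta=1+w\theta .
\]
Opening $e$ multiplies the weight by $w/r$ if it joins two distinct unmarked clusters. It multiplies the weight by $w$ in all other cases with $x_u=x_v$. So in $G$, the total weights of $x_v=1$ and $x_v=0$ are
\[
 Z^1=\gamma P_{11}+P_{01},\qquad Z^0=P_{10}+\beta_\theta P_{00},
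\]
and $H=\log(rZ^1/Z^0)$. In $G/e$, give the merged vertex the field $h_u+h_v$. Its effective field is then
\[
 \Hcon=\log\frac{rP_{11}}{\theta P_{00}} .
\]
Contraction is the limit $w_e\to\infty$, so $\Hcon\ge H$ by \eqref{eq:mono}.

\smallskip\noindent\emph{Step 2: the balanced splitting.}
The function
\[
 a\longmapsto\frac{(\gamma-e^a)P_{11}}{(\beta_\theta-e^{-a})P_{00}}
\]
equals $e^{\Hcon}/r\ge Z^1/Z^0$ at $a=0$, and tends to $0$ as $a\uparrow\log\gamma$. Fix $a\in[0,\log\gamma)$ at which it equals $Z^1/Z^0$, and set
\begin{equation}\label{eq:delta}
 \delta=\frac{(\gamma-e^a)P_{11}}{Z^1}=\frac{(\beta_\theta-e^{-a})P_{00}}{Z^0}\in(0,1).
\end{equation}
From now on $a$ is a constant and is not differentiated.

Consider $G-e$ with the field at $u$ raised by $a$. Its weights for $x_v=1$ and $x_v=0$ are $Y^1=e^aP_{11}+P_{01}$ and $Y^0=e^aP_{10}+P_{00}$, and its effective field at $v$ is $\Hdel=\log(rY^1/Y^0)$. As functions of the fields,
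\begin{equation}\label{eq:split}
 Z^1=Y^1+(\gamma-e^a)P_{11},\qquad Z^0=e^{-a}Y^0+\bigl[(1-e^{-a})P_{00}+w\,\theta P_{00}\bigr].
\end{equation}
At the given fields, the second summand is a $\delta$ fraction of the whole in both identities. Hence
\begin{equation}\label{eq:values}
 \Hdel=H-a,\qquad\Hcon=H-\Lambda,\qquad\text{where }\Lambda=\log\frac{\theta(\gamma-e^a)}{\beta_\theta-e^{-a}} .
\end{equation}

\smallskip\noindent\emph{Step 3: influences.}
The coefficients of $D$ are nonnegative, so $D\theta\le0$ by Lemma~\ref{lem:marks}. Thus $D\log P_{00}\ge D\log(\theta P_{00})$. Since $a\ge0$, both terms in the square bracket of \eqref{eq:split} are nonnegative. Applying $D$ to the logarithm of that bracket therefore gives at least $D\log(\theta P_{00})$. Differentiating the logarithms of both identities in \eqref{eq:split} and subtracting, we obtain
\begin{equation}\label{eq:average}
 DH\le(1-\delta)\,D\Hdel+\delta\,D\Hcon .
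\end{equation}

\smallskip\noindent\emph{Step 4: the induction hypothesis.}
Both smaller systems satisfy the assumptions of the theorem. In the first, the coefficient of $\partial/\partial h_u$ in \eqref{eq:star} has increased by $a$. With $\kappa=\partial\Hdel/\partial h_u$, the hypothesis reads
\begin{equation}\label{eq:hypdel}
 D\Hdel\le\Hdel-h_*-a\kappa .
\end{equation}
In the second, the merged vertex has coefficient $(h_u-h_*)+(h_v-h_*)+h_*$, and the derivative of $\Hcon$ in its field is $1$. So
\begin{equation}\label{eq:hypcon}
 D\Hcon\le\Hcon-2h_* .
\end{equation}
Combining \eqref{eq:values}--\eqref{eq:hypcon} gives
\[
 H-h_*-DH\ge(1-\delta)\,a\,(1+\kappa)+\delta\,(\Lambda+h_*).
\]
Finally, $\kappa=e^aP_{11}/Y^1-e^aP_{10}/Y^0$, so $1+\kappa=e^aP_{11}/Y^1+P_{00}/Y^0$. We have $Y^1=(1-\delta)Z^1$ and $Y^0=(1-\delta)e^aZ^0$. With \eqref{eq:delta} this yields
\[
 (1-\delta)(1+\kappa)=\frac{e^aP_{11}}{Z^1}+\frac{e^{-a}P_{00}}{Z^0}
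 =\delta\left(\frac{e^a}{\gamma-e^a}+\frac{e^{-a}}{\beta_\theta-e^{-a}}\right).
\]
Therefore $H-h_*-DH\ge\delta\bigl(\Theta(a,\theta,w)+h_*\bigr)$, which is nonnegative by Lemma~\ref{lem:onestep}.
\end{proof}

\section{From vertex influences to edge covariances}\label{sec:cov}

In this section $G$ is simple, $q>2$, and all fields are at least some $h_0>0$. Set
\begin{equation}\label{eq:constants}
 K=\frac{e^{h_0}+r}{e^{h_0}-1}>1,\qquad W=4qrK .
\end{equation}
We call a set $F$ of edges \emph{$\alpha$-independent} if
\[
 \Var\Bigl(\sum_{e\in F}y_e\omega_e\Bigr)\le\alpha\sum_{e\in F}y_e^2\,\Pr[\omega_e=0]\qquad\text{for all }y\in\mathbb R^F .
\]
This is a version of spectral independence \cite{ALO24}. We prove one bound for small activities and one for large activities.

\subsection{Light edges}

\begin{lemma}\label{lem:edgevertex}
For distinct edges $e$ and $f$,
\[
 0\le\Cov(\omega_e,\omega_f)\le K^2p_ep_f\sum_{u\in e}\sum_{z\in f}\Cov(x_u,x_z).
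\]
\end{lemma}

\begin{proof}
The lower bound is Proposition~\ref{prop:rc}(b). For $e=\{u,v\}$ put $\Gamma_e=K(m_u+m_v)-\pi_e$. We claim that $\Gamma_e$ is increasing in $A$ and in the fields.

As long as the event $C_u=C_v$ does not change, $\Gamma_e$ is an increasing function of $m_u$ and $m_v$, because the partial derivatives of $\pi_e$ are at most $1$. Now suppose a new edge merges $C_u$ and $C_v$, with total fields $h',h''\ge h_0$. Then $\pi_e$ increases by at most $1-m_um_v\le(1-m_u)+(1-m_v)$. Meanwhile $m_u$ increases by
\[
 (1-m_u)\,\frac{e^{h'}(e^{h''}-1)}{e^{h'+h''}+r}\ge(1-m_u)\,\frac{e^{h''}-1}{e^{h''}+r}\ge\frac{1-m_u}K ,
\]
and similarly for $m_v$. This proves the claim.

It follows that $\E\Gamma_e$ is nondecreasing in every activity and every field. Using \eqref{eq:edge} and $\E m_u=\E x_u$,
\begin{align*}
 \Cov(\omega_e,\omega_f)&=p_e\,w_f\frac{\partial\,\E\pi_e}{\partial w_f}\le Kp_e\sum_{u\in e}w_f\frac{\partial\,\E x_u}{\partial w_f}=Kp_e\sum_{u\in e}\Cov(x_u,\omega_f),\\
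 \Cov(x_u,\omega_f)&=p_f\,\frac{\partial\,\E\pi_f}{\partial h_u}\le Kp_f\sum_{z\in f}\frac{\partial\,\E x_z}{\partial h_u}=Kp_f\sum_{z\in f}\Cov(x_u,x_z).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:light}
Suppose all activities are at least $t>0$, and all fields are at least $h_c(q,t)+s$ with $s\ge0$. Let $\chi=\min\{n,1/s\}$. Then any set $F$ of edges with activity exactly $t$ is $t(1+4rK^3\chi)$-independent.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:influence} with $h_*=h_c(q,t)$. The influences \eqref{eq:inf} lie in $[0,1]$, so their sum over $z$ is at most $\min\{n,H_v/s\}\le(1+H_v)\chi$. Since $\Var(x_v)\le re^{-H_v}$,
\[
 \sum_z\Cov(x_v,x_z)\le r(1+H_v)e^{-H_v}\chi .
\]
Let $d_v=\sum_{e\ni v}p_e$. By \eqref{eq:mono}, $H_v$ can only decrease if we delete all edges not incident to $v$. What remains is a star, so
\[
 H_v\ge\sum_{e=\{u,v\}}\log\left(1+\frac{w_e(e^{h_u}-1)}{e^{h_u}+r+w_e}\right)\ge\sum_{e\ni v}\log\Bigl(1+\frac{p_e}K\Bigr)\ge\frac{d_v}{2K}.
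\]
As $H(1+H)e^{-H}\le1$ for $H\ge0$, we conclude that
\begin{equation}\label{eq:rowsum}
 d_v\sum_z\Cov(x_v,x_z)\le2rK\chi\qquad\text{for every }v .
\end{equation}

Put $p=t/(1+t)$. For $y\in\mathbb R^F$ let $\bar y_v=\sum_{e\in F,\,e\ni v}|y_e|$. By Cauchy--Schwarz, $p\,\bar y_v^{\,2}\le d_v\sum_{e\in F,\,e\ni v}y_e^2$. We use $\Var(\omega_e)\le p$, then Lemma~\ref{lem:edgevertex} with $2\bar y_v\bar y_z\le\bar y_v^{\,2}+\bar y_z^{\,2}$, and then \eqref{eq:rowsum}:
\[
 \Var\Bigl(\sum_{e\in F}y_e\omega_e\Bigr)\le p\|y\|^2+K^2p^2\sum_v\bar y_v^{\,2}\sum_z\Cov(x_v,x_z)\le p\,(1+4rK^3\chi)\,\|y\|^2 .
\]
The lemma follows because $\Pr[\omega_e=0]\ge1-p$ and $p/(1-p)=t$.
\end{proof}

\subsection{Heavy edges}

\begin{lemma}\label{lem:heavy}
If all activities are at least $t\ge W$, then $E$ is $(1+W/t)$-independent.
\end{lemma}

\begin{proof}
Define the total influence of an edge $e$ by
\[
 I_e=\sum_{f\ne e}\bigl(\Pr[\omega_f=1\mid\omega_e=1]-\Pr[\omega_f=1\mid\omega_e=0]\bigr).
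\]
The covariance matrix of $\omega$ has nonnegative entries, and its row sum at $e$ is at most $(1+I_e)\Pr[\omega_e=0]$. So it suffices to show $I_e\le W/t$. Let $I$ be the maximum of $I_e$ over all spanning subgraphs of $G$ and all their edges. Suppose it is attained in $G'$ at $e=\{u,v\}$.

Let $\nu$ be the measure $\widehat\phi$ for $G'-e$. In this proof clusters are taken in the graph with the ghost. Let $N$ be the number of closed non-ghost edges, and let $B$ be the event $C_u\ne C_v$. Conditioning on $\omega_e=0$ gives $\nu$, and conditioning on $\omega_e=1$ gives $\nu$ reweighted by $q-r\one_B$. Hence
\begin{equation}\label{eq:Ibound}
 I=\frac{r\Cov_\nu(\one_B,N)}{q-r\,\nu(B)}\le r\Cov_\nu(\one_B,N).
\end{equation}

For $S\subseteq V$, let $\partial S$ be the set of edges of $G'-e$ between $S$ and $V\setminus S$. We claim that for $z\in S$,
\begin{equation}\label{eq:cluster}
 \E_\nu[N\mid C_z=S]\le\E_\nu[N\mid\partial S\text{ is closed}]\le\E_\nu N+(1+I)\,|\partial S| .
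\end{equation}
Under both conditionings $\partial S$ is closed, and the edges outside $S$ have the random-cluster law of the graph with $S$ removed. Given $C_z=S$, the edges inside $S$ are independent Bernoulli$(p_f)$ variables conditioned to connect $S$. Each is therefore open with probability at least $p_f$. Under the other conditioning it is open with probability at most $p_f$. This gives the first inequality. For the second, close the edges of $\partial S$ one at a time; each step raises the mean of $N$ by at most $1+I$.

The event $B$ is the disjoint union of the events $\{C_u=S\}$ with $S\subseteq V\setminus\{v\}$ and the events $\{C_v=S,\ g\in C_u\}$ with $S\subseteq V\setminus\{u\}$. In the second family, $g\in C_u$ is an increasing event of the edges outside $S$, so it can only lower the conditional mean of $N$. By \eqref{eq:Ibound} and \eqref{eq:cluster},
\begin{equation}\label{eq:Irec}
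 I\le r(1+I)\sum_{z\in\{u,v\}}\E_\nu\bigl[\,|\partial C_z|\,\one[g\notin C_z]\,\bigr].
\end{equation}

To bound the expectation, explore from the set $\{z\}$. In each step, reveal a new non-ghost edge leaving the current set. If it is open, add its other endpoint to the set and reveal the ghost edge of that endpoint. Stop when an open ghost edge is found or no unrevealed non-ghost edge leaves the set.

By Proposition~\ref{prop:rc}(a), given the past, a step finds its edge closed with probability at most $q/(t+q)$. It finds an open ghost edge with probability at least $\frac t{t+q}\cdot\frac1K$. The latter happens at most once, so the expected number of non-ghost edges found closed is at most $qK/t$. If $g\notin C_z$, every edge of $\partial C_z$ is found closed.

Thus \eqref{eq:Irec} gives $I\le\frac W{2t}(1+I)$. Since $t\ge W$, this implies $I\le W/t$.
\end{proof}

\section{Mixing from covariance bounds}\label{sec:loc}

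We keep the constant $W$ from \eqref{eq:constants} and put $\ell_e=\min\{w_e,W\}$. Sample $A\sim\phi$. Independently, give each edge a clock $T_e$ with $\Pr[T_e>t]=\min\{1,\ell_e/t\}$. At time $t>0$ we have revealed
\[
 R_t=\{e\notin A:T_e\le t\}.
\]
A closed edge stays unrevealed with probability $\min\{1,\ell_e/t\}$, while an open edge always does. So the law $\phi_t$ of $A$ given the history is the distribution \eqref{eq:rc} on $G-R_t$, with the same fields and with activities
\begin{equation}\label{eq:wt}
 w_e(t)=w_e\max\{1,t/\ell_e\}\ge t .
\end{equation}
Call the edges of $F_t=\{e\notin R_t:\ell_e<t\}$ \emph{active}. If $t\le W$, every active edge has activity exactly $t$.

For a function $f$ of $A$, let $\mathcal V(t)=\E\Var_{\phi_t}(f)$. This is continuous in $t$, and smooth away from the values $\ell_e$.

\begin{lemma}\label{lem:loc}
Suppose $t$ is not one of the values $\ell_e$, and $F_t$ is $\alpha$-independent under $\phi_t$ for every outcome of $R_t$. Then $t\,\mathcal V'(t)\ge-\alpha\,\mathcal V(t)$. Moreover,
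\[
 \limsup_{t\to\infty}\,t\,\mathcal V(t)\le(W+q)\,m\,\mathcal E(f).
\]
\end{lemma}

\begin{proof}
An active edge $e$ is revealed at rate $\phi_t(\omega_e=0)/t$. The martingale $\E_{\phi_t}f$ then jumps by $-y_e$, where $y_e=\Cov_{\phi_t}(f,\omega_e)/\phi_t(\omega_e=0)$. Between jumps it has finite variation. Since $\mathcal V(t)=\E_\phi f^2-\E(\E_{\phi_t}f)^2$, we get
\[
 -t\,\mathcal V'(t)=\E Q,\qquad\text{where }Q=\sum_{e\in F_t}y_e^2\,\phi_t(\omega_e=0).
\]
Now $Q=\Cov_{\phi_t}\bigl(f,\sum_{e\in F_t}y_e\omega_e\bigr)\le\sqrt{\Var_{\phi_t}(f)\cdot\alpha Q}$. So $Q\le\alpha\Var_{\phi_t}(f)$, which proves the first claim.

For $t>W$, given $A$, each closed edge $e$ is unrevealed independently with probability $\ell_e/t$. The set $E\setminus R_t$ is known at time $t$, so
\[
 \mathcal V(t)\le\E\bigl(f(A)-f(E\setminus R_t)\bigr)^2
 =\frac1t\sum_A\sum_{e\notin A}\phi(A)\,\ell_e\bigl(f(A\cup e)-f(A)\bigr)^2+O(t^{-2}).
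\]
Compare this with \eqref{eq:dirichlet}, using
\[
 \frac{\phi(A\cup e)}{\phi(A)+\phi(A\cup e)}\ge\frac{w_e}{w_e+q}\ge\frac{\ell_e}{W+q}.\qedhere
\]
\end{proof}

\section{Construct the two-phase gadget}\label{sec:gadget}

Fix an integer $q\ge3$ and $0<h<h_c(q)$. In this section constants depend only on $q$ and $h$. On the simplex of probability vectors $\rho\in\mathbb R^q$, define
\[
 \Phi(\rho)=\frac J2\|\rho\|^2+h\rho_1-\sum_i\rho_i\log\rho_i,\qquad\text{where }J=\frac{2r(\log r-h)}{r-1}.
\]
The following description of the maximisers is known \cite{BCC06,GRW10}. We include the short proof.

\begin{lemma}\label{lem:phases}
The function $\Phi$ has exactly two maximisers $\rho^0$ and $\rho^1$. They lie in the interior of the simplex and satisfy $\|\rho^1\|>\|\rho^0\|$. There is $c>0$ such that $\Phi(\rho)\le\max\Phi-c\min_{j}\|\rho-\rho^j\|^2$ for all $\rho$.
\end{lemma}

\begin{proof}
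A maximiser $\rho$ is interior, because the entropy has infinite slope at the boundary. As $h>0$, swapping coordinates shows that $\rho_1$ is a largest coordinate. Stationarity says that $J\rho_i-\log\rho_i+h\one[i=1]$ does not depend on $i$, so in fact $\rho_1>\rho_i$ for $i\ge2$.

The Hessian is diagonal with entries $J-1/\rho_i$. If $\rho_i\ge1/J$ for some $i\ge2$, then moving mass between coordinates $1$ and $i$ has positive second derivative, which is impossible. So $\rho_i<1/J$ for all $i\ge2$. The function $Jy-\log y$ is injective on $(0,1/J)$, hence $\rho_2=\dots=\rho_q$.

On this line write $\rho_1=(1+\xi)/2$. Then
\[
 4\|\rho\|^2=\Bigl(1+\frac1r\Bigr)(1+\xi^2)+2\Bigl(1-\frac1r\Bigr)\xi .
\]
By the choice of $J$, the terms of $\Phi$ that are linear in $\xi$ cancel, leaving
\[
 \frac{\mathrm d\Phi}{\mathrm d\xi}=\frac{Jq}{4r}\,\xi-\operatorname{artanh}\xi .
\]
The condition $h<h_c(q)$ says exactly that $Jq/(4r)>1$. So there are two nondegenerate maximisers $\pm\xi_*$ on the line, and the one with $\xi=\xi_*>0$ has the larger norm.

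The remaining tangent directions are supported on the coordinates $i\ge2$. They are orthogonal to the line with respect to the Hessian, and the Hessian is negative definite on them. The quadratic bound follows by compactness.
\end{proof}

The gadget is $K_{N,N}$ with bias $h$ at every vertex and weight $J/N+\tau/N^2$ on every edge. The \emph{type} of a configuration is the pair $(\rho,\rho')$ of empirical distributions of the states on the left and on the right. Given $\eta>0$, a configuration is in \emph{phase} $j\in\{0,1\}$ if both $\rho$ and $\rho'$ are within distance $\eta$ of $\rho^j$. Let $Y_j$ be the total weight of phase $j$, and let $Y_\bot$ be the total weight of the configurations in neither phase.

\begin{lemma}\label{lem:gadget}
There are constants $\eta_0,c,C>0$ with the following property. Let $b\in\mathbb R$, $\eta\le\eta_0$ and $N\ge C\bigl(1/\eta+|b|+\log N\bigr)$. Then there is $\tau$ for which the edge weights are positive and
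\[
 Y_1=e^bY_0,\qquad Y_\bot\le Y_0\exp\bigl(C(|b|+\log N)-c\eta^2N\bigr).
\]
\end{lemma}

\begin{proof}
By the standard estimate for multinomial coefficients, the total weight of the type $(\rho,\rho')$ has logarithm
\[
 N\Bigl(\Phi(\rho)+\Phi(\rho')-\frac J2\|\rho-\rho'\|^2\Bigr)+\tau\langle\rho,\rho'\rangle+O(\log N).
\]
There are $N^{O(1)}$ types, and one of them is within $O(1/N)$ of $(\rho^j,\rho^j)$. By Lemma~\ref{lem:phases}, at $\tau=0$ we have
\[
 \log Y_j=2N\max\Phi+O(\log N),\qquad\log Y_\bot\le2N\max\Phi-c\eta^2N+O(\log N).
\]
The derivatives of $\log Y_0$, $\log Y_1$ and $\log Y_\bot$ in $\tau$ are averages of $\langle\rho,\rho'\rangle\in[0,1]$. That of $\log Y_j$ is within $2\eta$ of $\|\rho^j\|^2$. For small $\eta_0$, the derivative of $\log(Y_1/Y_0)$ therefore lies between a positive constant and $1$. So this function equals $b$ at a point with $|\tau|=O(|b|+\log N)$, and the claims follow.
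\end{proof}

Summing over types computes $Y_0$ and $Y_1$ in time polynomial in $N$. Hence $\tau$ can be found by bisection. An approximation to $\rho^j$ is enough for this, because the same estimate with $\eta/2$ shows that types near the boundary of a phase carry a negligible share of its weight once $\eta^2N$ is large compared with $|b|+\log N$.

\section{Proof of main results}

\subsection{Relaxation time of the Glauber dynamics}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Take $h_0=h_c(q,w)>0$ in Section~\ref{sec:cov}, so that $K$ and $W$ depend only on $q$ and $w$. Fix $f$, and run the process of Section~\ref{sec:loc}. Every $\phi_t$ lives on a simple graph and has the original fields.

For $t\ge W$, Lemmas~\ref{lem:heavy} and~\ref{lem:loc} and \eqref{eq:wt} give $(t\mathcal V)'\ge-(W/t^2)\,(t\mathcal V)$. Integrating from $W$ to $\infty$,
\begin{equation}\label{eq:late}
 W\,\mathcal V(W)\le\mathrm e\,(W+q)\,m\,\mathcal E(f).
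\end{equation}
Nothing is revealed before time $\min_e\ell_e$. So if $w\ge W$ then $\mathcal V(W)=\Var_\phi(f)$ and we are done.

Assume $w<W$. Then $\mathcal V(t)\to\Var_\phi(f)$ as $t\downarrow w$. Let $c=c(q,W)$ be as in Lemma~\ref{lem:onestep}, and put $\chi_0=\min\{n,1/s\}$. For $w<t\le W$, all fields are at least $h_c(q,t)+s+c(t-w)$. So Lemma~\ref{lem:light} applies to $\phi_t$ and $F_t$ with
\[
 \chi(t)=\min\Bigl\{n,\frac1{s+c(t-w)}\Bigr\}\le\frac2{1/\chi_0+c(t-w)} .
\]
By Lemma~\ref{lem:loc}, $\mathcal V'(t)\ge-(1+4rK^3\chi(t))\,\mathcal V(t)$. Integrating from $w$ to $W$,
\[
 \Var_\phi(f)\le e^{W}\,(1+cW\chi_0)^{8rK^3/c}\;\mathcal V(W).
\]
Together with \eqref{eq:late}, this proves the theorem.
\end{proof}

\subsection{Sampling and approximate counting}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Theorem~\ref{thm:gap} with $w=s=0$ gives $\trel\le mn^{O(1)}$. Given any other edges, $e$ is open with probability at least $w_e/(w_e+q)$ and closed with probability at least $1/(1+w_e)$. Hence $\log(1/\min_A\phi(A))$ is polynomial in the input length. A step of the chain needs only the clusters of the two endpoints. By \eqref{eq:mix} we can sample from $\phi$, and hence from $\mu$, in the stated time.

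For counting, list the edges as $e_1,\dots,e_m$ and let $G_i=(V,\{e_1,\dots,e_i\})$. Then
\[
 Z(G_0)=\prod_v(e^{h_v}+r),\qquad\frac{Z(G_i)}{Z(G_{i-1})}=1+w_{e_i}\,\E_{G_{i-1}}\pi_{e_i}.
\]
Each $G_i$ satisfies the hypothesis, and $\pi_{e_i}\in[1/q,1]$. So polynomially many samples estimate each ratio to within relative error $\varepsilon/(4m)$ with failure probability at most $1/(4m)$. The product of the estimates gives an FPRAS, as in \cite{JVV86}.
\end{proof}

\subsection{Hardness below the threshold}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $(U,U',F)$ be a bipartite graph with $n$ vertices and $F\ne\emptyset$. Let $\mathcal I$ be its number of independent sets, and fix $\varepsilon\in(0,1)$. Put $M=n+\log(10/\varepsilon)$ and
\[
 Z_B=\sum_{y\in\{0,1\}^{U\cup U'}}\exp\Bigl(-M\sum_{(i,j)\in F}y_i(1-y_j)\Bigr),
\]
where edges are written with $i\in U$ and $j\in U'$. The exponent vanishes exactly when $\{i\in U:y_i=1\}\cup\{j\in U':y_j=0\}$ is independent. So $\mathcal I\le Z_B\le(1+\varepsilon/10)\,\mathcal I$.

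For $y,y'\in\{0,1\}$ we can write
\[
 \langle\rho^y,\rho^{y'}\rangle=c_0+c_1(y+y')+c_2\,yy',\qquad c_0>0,\quad c_2=\|\rho^1-\rho^0\|^2>0 .
\]
Set $L=M/c_2$ and $\eta=\min\{\eta_0,\varepsilon/(20L|F|)\}$. For each vertex $i$, take a gadget from Lemma~\ref{lem:gadget} with
\[
 b_i=-\bigl(Lc_1+M\one[i\in U]\bigr)\deg(i).
\]
For each $(i,j)\in F$, join every left vertex of gadget $i$ to every right vertex of gadget $j$ by an edge of weight $L/N^2$. The result is a positively weighted restricted machine with all biases equal to $h$.

Let $(\rho_{(i)},\rho'_{(i)})$ be the type of gadget $i$, and write $Y^{(i)}_0,Y^{(i)}_\bot$ for its weights. The new edges for $(i,j)$ contribute the factor $\exp(L\langle\rho_{(i)},\rho'_{(j)}\rangle)$. If the two gadgets are in phases $y_i$ and $y_j$, this inner product is within $2\eta$ of $\langle\rho^{y_i},\rho^{y_j}\rangle$. By the choice of $L$ and $b_i$, the configurations in which every gadget is in a phase have total weight within a factor $e^{\pm\varepsilon/10}$ of
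\[
 \mathcal Y\,Z_B,\qquad\text{where }\mathcal Y=e^{Lc_0|F|}\prod_iY_0^{(i)} .
\]
All other configurations have total weight at most
\[
 \mathcal Y\cdot e^{L|F|}\,\sum_i\frac{Y_\bot^{(i)}}{Y_0^{(i)}}\,\prod_{j\ne i}\Bigl(1+e^{b_j}+\frac{Y_\bot^{(j)}}{Y_0^{(j)}}\Bigr).
\]
The quantities $L$, $|b_i|$ and $1/\eta$ are polynomial in $n/\varepsilon$. By Lemma~\ref{lem:gadget}, a sufficiently large $N=\mathrm{poly}(n/\varepsilon)$ makes the last expression at most $\varepsilon\mathcal Y/10$. Since $Z_B\ge1$, the ratio $Z/\mathcal Y$ is within a factor $e^{\pm\varepsilon/3}$ of $\mathcal I$.

The normalisation $\mathcal Y$ and the edge activities can be computed to relative error $1/\mathrm{poly}(n/\varepsilon)$, for any desired polynomial, in polynomial time. Rounding the activities to rationals of this precision changes $Z$ negligibly. So an FPRAS for $Z$ gives one for $\mathcal I$.
\end{proof}

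\appendix

\section{The one-step inequality}\label{app:onestep}

We prove Lemma~\ref{lem:onestep}. Put $X=(1+w)e^{-a}-1$ and $Y=(1+w\theta)e^a-1$, both positive. Then
\[
 \Theta=\frac aX+\frac aY+\log\frac XY+2a+\log\theta .
\]

\smallskip\noindent\emph{Dependence on $\theta$.}
Since $w\theta e^a=Y-(e^a-1)$ and $a\le e^a-1<Y$,
\[
 \theta\,\frac{\partial\Theta}{\partial\theta}=1-\Bigl(1-\frac{e^a-1}Y\Bigr)\Bigl(1+\frac aY\Bigr)\ge0 .
\]
So it suffices to bound $\Theta$ at $\theta=1/r$, which we now fix. Then $1+w\theta=\beta$ and $1+w=\gamma$, as in \eqref{eq:hc}.

\smallskip\noindent\emph{Dependence on $a$.}
We have $\partial_aX=-(1+X)$ and $\partial_aY=1+Y$, and hence
\[
 \frac{\partial\Theta}{\partial a}=a\left(\frac{1+X}{X^2}-\frac{1+Y}{Y^2}\right).
\]
The function $(1+y)/y^2$ is decreasing. As $a$ grows, $X$ decreases from $w$ and $Y$ increases from $w/r$. So $\Theta$ strictly decreases until $X=Y$ and increases afterwards. At the minimum,
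\[
 a=\frac12\log\frac\gamma\beta,\qquad X=Y=\sqrt{\beta\gamma}-1,\qquad\Theta=2a\Bigl(1+\frac1X\Bigr)-\log r=-h_c(q,w).
\]
This proves the inequality. Since $\Theta=0$ at $a=0$, it also shows $h_c(q,w)>0$.

\smallskip\noindent\emph{Dependence on $w$.}
Let $a$ and $X$ denote their values at the minimum. As $w\downarrow0$ we have $a\sim w(r-1)/(2r)$ and $X\sim w(r+1)/(2r)$. So $h_c(q,w)\to\log r-2(r-1)/(r+1)=h_c(q)$.

Because $\partial_a\Theta=0$ at the minimum, $-\partial_wh_c(q,w)$ equals $\partial_w\Theta$ there. Using $we^{-a}=X+1-e^{-a}$ and $w\theta e^a=X+1-e^a$, we find
\[
 -\frac{\partial h_c(q,w)}{\partial w}=\frac{e^{-a}(X-a)-\theta e^a(X+a)}{X^2}
 =\frac{2X(\sinh a-a)+2a(\cosh a-1)}{wX^2}\ge\frac{a^3}{wX^2}.
\]
The right side is continuous and positive for $w>0$, and it has a positive limit as $w\downarrow0$. It is therefore bounded below on $(0,T]$ by a positive constant. Integrating gives the last claim of the lemma, and also shows that $h_c(q)>0$.

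\section{Monotonicity of the marks}\label{app:marks}

We prove Lemma~\ref{lem:marks}. For $F\subseteq E$, let $Z_r(F)$ be the standard random-cluster partition function of $(V,F)$ with cluster weight $r\ge1$, and let $\phi_{r,F}$ be the corresponding measure. For $e=\{u,v\}\notin F$,
\[
 \frac{Z_r(F\cup e)}{Z_r(F)}=1+w_e\left(\frac1r+\Bigl(1-\frac1r\Bigr)\phi_{r,F}(C_u=C_v)\right).
\]
This ratio is at least $1$, and it is increasing in $F$ by Proposition~\ref{prop:rc}(b). So $\log Z_r$ is increasing and supermodular.

Let $E[S]$ be the set of edges inside $S\subseteq V$. We have $E[S\cap S']=E[S]\cap E[S']$ and $E[S\cup S']\supseteq E[S]\cup E[S']$. Hence $S\mapsto\log Z_r(E[S])$ is supermodular too.

Let $S=\{v:x_v=0\}$. Summing \eqref{eq:joint} over $A$ shows that $x$ has weight
\[
 e^{\sum_vh_vx_v}\cdot\prod_{e\in E[V\setminus S]}(1+w_e)\cdot r^{|S|-|V|}\,Z_r(E[S]).
\]
Each factor is log-supermodular in $x$. So the law of $x$ satisfies the FKG lattice condition, and so does its conditioning on $x_u=x_v=0$. The FKG inequality \cite{FKG71} gives $\Cov(x_v,x_z)\ge0$.

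Given $x$, the open edges inside $S$ have law $\phi_{r,E[S]}$. Thus for $u,v\in S$, the quantity $\psi(x)=\Pr[C_u=C_v\mid x]$ does not depend on the fields and is decreasing in $x$. By the FKG inequality again,
\[
 \frac\partial{\partial h_z}\Pr[C_u=C_v\mid x_u=x_v=0]=\Cov\bigl(x_z,\psi(x)\bigm| x_u=x_v=0\bigr)\le0 .
\]

\begin{thebibliography}{GSVY16}

\bibitem[AHS85]{AHS85} D.~H. Ackley, G.~E. Hinton, and T.~J. Sejnowski. A learning algorithm for Boltzmann machines. \emph{Cogn. Sci.}, 9(1):147--169, 1985.

\bibitem[ALO24]{ALO24} N.~Anari, K.~Liu, and S.~Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. \emph{SIAM J. Comput.}, 53(6), 2024.

\bibitem[BBC23]{BBC23} F.~Bencs, M.~Borb\'enyi, and P.~Csikv\'ari. Random cluster model on regular graphs. \emph{Comm. Math. Phys.}, 399, 2023.

\bibitem[BBCK00]{BBCK00} M.~Biskup, C.~Borgs, J.~T. Chayes, and R.~Koteck\'y. Gibbs states of graphical representations of the Potts model with external fields. \emph{J. Math. Phys.}, 41(3), 2000.

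\bibitem[BCC06]{BCC06} M.~Biskup, L.~Chayes, and N.~Crawford. Mean-field driven first-order phase transitions in systems with long-range interactions. \emph{J. Stat. Phys.}, 122(6), 2006.

\bibitem[BD24]{BD24} R.~Bauerschmidt and B.~Dagallier. Log-Sobolev inequality for near critical Ising models. \emph{Comm. Pure Appl. Math.}, 77(4), 2024.

\bibitem[BGPZ26]{BGPZ26} A.~Blanca, R.~Gheissari, H.~Park, and X.~Zhang. Rapid mixing of Potts Glauber dynamics throughout uniqueness. arXiv:2610.42059, 2026.

\bibitem[CCYZ25]{CCYZ25} X.~Chen, Z.~Chen, Y.~Yin, and X.~Zhang. Rapid mixing at the uniqueness threshold. In \emph{STOC}, 2025.

\bibitem[CE22]{CE22} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. In \emph{FOCS}, pages 110--122, 2022.

\bibitem[CFYZ21]{CFYZ21} X.~Chen, W.~Feng, Y.~Yin, and X.~Zhang. Rapid mixing of Glauber dynamics via spectral independence for all degrees. In \emph{FOCS}, pages 137--148, 2021.

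\bibitem[CZ23]{CZ23} X.~Chen and X.~Zhang. A near-linear time sampler for the Ising model with external field. In \emph{SODA}, pages 4478--4503, 2023.

\bibitem[DGGJ04]{DGGJ04} M.~Dyer, L.~A. Goldberg, C.~Greenhill, and M.~Jerrum. The relative complexity of approximate counting problems. \emph{Algorithmica}, 38(3):471--500, 2004.

\bibitem[ES88]{ES88} R.~G. Edwards and A.~D. Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. \emph{Phys. Rev. D}, 38(6):2009--2012, 1988.

\bibitem[FGW23]{FGW23} W.~Feng, H.~Guo, and J.~Wang. Swendsen--Wang dynamics for the ferromagnetic Ising model with external fields. \emph{Inf. Comput.}, 294:105066, 2023.

\bibitem[FGY26a]{FGY26a} Weiming Feng, Heng Guo, and Minji Yang. Rapid mixing in positively weighted restricted Boltzmann machines. arXiv:2604.00963, 2026.

\bibitem[FGY26b]{FGY26b} Weiming Feng, Heng Guo, and Yichun Yang. Fast counting and sampling for ferromagnetic two-spin systems. arXiv:2607.05248, 2026.

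\bibitem[FKG71]{FKG71} C.~M. Fortuin, P.~W. Kasteleyn, and J.~Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.}, 22:89--103, 1971.

\bibitem[GHS70]{GHS70} R.~B. Griffiths, C.~A. Hurst, and S.~Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. \emph{J. Math. Phys.}, 11:790--795, 1970.

\bibitem[GJ07]{GJ07} L.~A. Goldberg and M.~Jerrum. The complexity of ferromagnetic Ising with local fields. \emph{Combin. Probab. Comput.}, 16(1):43--61, 2007.

\bibitem[GJ12]{GJ12} L.~A. Goldberg and M.~Jerrum. Approximating the partition function of the ferromagnetic Potts model. \emph{J. ACM}, 59(5), 2012.

\bibitem[GJ18]{GJ18} H.~Guo and M.~Jerrum. Random cluster dynamics for the Ising model is rapidly mixing. \emph{Ann. Appl. Probab.}, 28(2):1292--1313, 2018.

\bibitem[GL18]{GL18} H.~Guo and P.~Lu. Uniqueness, spatial mixing, and approximation for ferromagnetic 2-spin systems. \emph{ACM Trans. Comput. Theory}, 10(4):17, 2018.

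\bibitem[GLL20]{GLL20} H.~Guo, J.~Liu, and P.~Lu. Zeros of ferromagnetic 2-spin systems. In \emph{SODA}, pages 181--192, 2020.

\bibitem[Gri06]{Gri06} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem[GRW10]{GRW10} D.~Gandolfo, J.~Ruiz, and M.~Wouts. Limit theorems and coexistence probabilities for the Curie--Weiss Potts model with an external field. \emph{Stochastic Process. Appl.}, 120(1), 2010.

\bibitem[GSVY16]{GSVY16} A.~Galanis, D.~\v{S}tefankovi\v{c}, E.~Vigoda, and L.~Yang. Ferromagnetic Potts model: refined \#BIS-hardness and related results. \emph{SIAM J. Comput.}, 45(6), 2016.

\bibitem[H\"ag99]{Hag99} O.~H\"aggstr\"om. Positive correlations in the fuzzy Potts model. \emph{Ann. Appl. Probab.}, 9(4), 1999.

\bibitem[JS93]{JS93} M.~Jerrum and A.~Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.}, 22(5):1087--1116, 1993.

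\bibitem[JVV86]{JVV86} M.~Jerrum, L.~Valiant, and V.~Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.}, 43:169--188, 1986.

\bibitem[KW07]{KW07} J.~Kahn and N.~Weininger. Positive association in the fractional fuzzy Potts model. \emph{Ann. Probab.}, 35(6), 2007.

\bibitem[LP17]{LP17} D.~A. Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}. American Mathematical Society, second edition, 2017.

\bibitem[LY26]{LY26} J.~Liu and Y.~Yin. Approximating \#BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657, 2026.

\bibitem[SMH07]{SMH07} R.~Salakhutdinov, A.~Mnih, and G.~E. Hinton. Restricted Boltzmann machines for collaborative filtering. In \emph{ICML}, pages 791--798, 2007.

\bibitem[Smo86]{Smo86} P.~Smolensky. Information processing in dynamical systems: foundations of harmony theory. In \emph{Parallel Distributed Processing}, pages 194--281. MIT Press, 1986.

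\bibitem[Wei06]{Wei06} D.~Weitz. Counting independent sets up to the tree threshold. In \emph{STOC}, pages 140--149, 2006.

\end{thebibliography}

\end{document}
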